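\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\FF{{\mathcal F}}
\newcommand\MM{{\mathcal M}}

\title[Finite antipodal spaces and periods of nonexpansive maps]{Deformations of finite antipodal spaces and the periods of sup-norm nonexpansive maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every bounded orbit of a sup-norm nonexpansive self-map of a closed subset of $\R^n$ is attracted to a periodic orbit. Nussbaum conjectured in 1990 that the period is at most $2^n$. The best general bound known to us, due to Lemmens and Scheutzow, is of order $3^n/\sqrt n$.

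\medskip

We prove the conjecture. More generally, we show that a bounded subset of $(\R^n,\|\cdot\|_\infty)$ with a transitive commuting family of nonexpansive self-maps has at most $2^n$ points. We regard such a set as a finite antipodal space and push it a short distance into its injective filling. This changes the metric but keeps both the symmetry and the embedding in $\R^n$. After finitely many such deformations the equality cases of the triangle inequality become simple enough for the points to be labelled by distinct vertices of the $n$-cube.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A map $F\colon\Omega\to\Omega$, where $\Omega\subset\R^n$, is called {\it sup-norm nonexpansive} if $\|F(x)-F(y)\|_\infty\le\|x-y\|_\infty$ for all $x,y\in\Omega$. Such maps arise in dynamic programming, in the theory of stochastic games and, after a logarithmic change of coordinates, in nonlinear Perron--Frobenius theory. Their long-term behaviour is very restricted: if $\Omega$ is closed, then every bounded orbit converges to a periodic orbit, and the period is bounded in terms of $n$ alone. This goes back to work of Akcoglu and Krengel \cite{AK} on the $\ell_1$-norm, and of Weller \cite{Wel}, Martus \cite{Mar}, Nussbaum \cite{Nus} and Sine \cite{Sin} on the sup-norm and other polyhedral norms. We refer to \cite[Chapter 4]{LN} for an account of the subject. The central remaining problem has been to find the largest possible period.

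\medskip

The vertices of the cube $\{0,1\}^n$ are at mutual distance one, so permuting them cyclically gives a periodic orbit of length $2^n$. Nussbaum \cite{Nus} conjectured that no longer orbit exists. Lyons and Nussbaum \cite{LyN} verified this for $n\le3$, and studied the problem in the wider setting of sets with a transitive abelian group of isometries. For general $n$, Blokhuis and Wilbrink \cite{BW} gave a short proof of the bound $(2n)^n$, and Martus \cite{Mar} obtained the bound $n!\,2^n$. Lemmens and Scheutzow \cite{LS} proved that the period is at most
\[
\max_{0\le k\le n}2^k\binom nk,
\]
which is of order $3^n/\sqrt n$. To our knowledge this is the best general bound so far.

\medskip

Our approach is related to, and takes its terminology from, the study of boundaries of negatively curved spaces. Biswas \cite{Bis} associated to every {\it antipodal space} $Z$ a filling $\MM(Z)$. This is an injective metric space, whose points are the functions on $Z$ with vanishing {\it discrepancy}. It is a polyhedral complex when $Z$ is finite \cite{BP24}. Biswas and Pal Choudhury \cite{BP25} compare antipodal spaces through their fillings. They replace points of $Z$ by points of the filling and read off the geometry from these, and they move functions from one antipodal space to another, using the discrepancy to measure how far the result is from being a point of the filling. Their purpose is to prove convergence theorems. We use a similar passage between a space and its filling in order to {\it change} the space. A periodic orbit is a finite antipodal space, and we replace it by a nearby orbit in its filling which has a simpler metric. Our first result is the conjecture of Nussbaum.

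\begin{theorem}\label{periods}
Let $\Omega\subset\R^n$ and let $F\colon\Omega\to\Omega$ be sup-norm nonexpansive. Then every periodic point of $F$ has minimal period at most $2^n$.

Conversely, every integer $p$ with $1\le p\le2^n$ is the minimal period of a periodic point of some sup-norm nonexpansive map $\R^n\to\R^n$.
\end{theorem}

The following sharp form of the convergence theorem for orbits also holds.

\begin{coro}\label{convergence}
Let $\Omega\subset\R^n$ be closed, let $F\colon\Omega\to\Omega$ be sup-norm nonexpansive, and let $x\in\Omega$ have bounded orbit. Then there is an integer $1\le p\le2^n$ such that $F^{kp}(x)$ converges as $k\to\infty$.
\end{coro}

The cyclic structure of the orbit plays no role in the proof, and only commutativity is needed. A family $\FF$ of self-maps of a set $S$ is called {\it transitive} if for all $x,y\in S$ there is $F\in\FF$ with $F(x)=y$. We prove:

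\begin{theorem}\label{abelian}
Let $S\subset\R^n$ be a bounded set which admits a transitive family of pairwise commuting sup-norm nonexpansive self-maps. Then $S$ has at most $2^n$ points.
\end{theorem}

Commutativity cannot be dropped: the dihedral group of order eight acts transitively by isometries on the eight points $(\pm1,\pm2)$, $(\pm2,\pm1)$ of $\R^2$.

\medskip

A set $S$ as in Theorem \ref{abelian} can be identified with an abelian group $G$ with a norm $|\cdot|$. We call the norm {\it $n$-realizable} if $G$, with the metric $|x-y|$, embeds isometrically in $(\R^n,\|\cdot\|_\infty)$. Two nonzero elements $k,l$ are called {\it opposite}, written $k\perp l$, if $|k-l|=|k|+|l|$. If there are no opposite elements, the bound $2^n$ is elementary. Indeed, a point cannot then be the upper end of one pair and the lower end of another pair whose distances are attained in the same coordinate, so the points can be labelled by distinct sign vectors. The whole difficulty lies in the opposite pairs. Our deformations do not remove all of them, but those which remain have a very special form.

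\begin{theorem}\label{structure}
Let $G$ be a finite abelian group which admits an $n$-realizable norm. Then $G$ admits an $n$-realizable norm and a subset $J=-J$ with the following properties. Whenever $k\perp l$ for this norm,
\begin{enumerate}[(1)]
\item we also have $-k\perp l$;
\item exactly one of $k,l$ belongs to $J$.
\end{enumerate}
\end{theorem}

For such a norm we again obtain a labelling by sign vectors. A pair of points is separated in the {\it first} coordinate attaining its distance if its difference lies in $J$, and in the {\it last} such coordinate otherwise.

\medskip

Finally, we indicate what is taken from earlier work. Chains along which the triangle inequality is an equality were studied in this context in \cite{LyN}. Non-extendable (``extreme'') pairs, and the encoding of a point by its role in each coordinate, are the main tools of \cite{LS}. Extremal functions and injective hulls are due to Isbell \cite{Isb} and Dress \cite{Dre}, and the local description of the hull by a graph of tight pairs, which underlies Section \ref{deformation}, appears in \cite{Dre} and \cite{Lan}. As far as we know, the deformation of the metric, Theorem \ref{structure} and the first/last coordinate rule are new. We prove everything that we need, apart from Ramsey's theorem and standard compactness results.

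\section{Preliminaries and definitions}\label{preliminaries}

Throughout, $n\ge1$, the space $\R^n$ carries the sup-norm, and abelian groups are written additively.

\subsection{Norms on abelian groups and opposite elements}\hfill\\

\noindent A {\it norm} on an abelian group $G$ is a function $|\cdot|\colon G\to[0,\infty)$ which vanishes only at $0$ and satisfies $|-k|=|k|$ and $|k+l|\le|k|+|l|$. Norms correspond to translation invariant metrics through $d(x,y)=|x-y|$.

\begin{definition}[{\bf Realization}]
A realization of a norm on $G$ in $\R^n$ is a map $f=(f_1,\dots,f_n)\colon G\to\R^n$ such that $\|f(x)-f(y)\|_\infty=|x-y|$ for all $x,y\in G$. The norm is $n$-realizable if such a map exists.
\end{definition}

We say that $y$ lies {\it between} $x$ and $z$ if $d(x,z)=d(x,y)+d(y,z)$. In that case every $1$-Lipschitz function $g\colon G\to\R$ satisfies
\begin{equation}\label{between}
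g(z)-g(x)=d(x,z)\quad\Longrightarrow\quad g(y)-g(x)=d(x,y)\ \text{ and }\ g(z)-g(y)=d(y,z).
\end{equation}

\begin{definition}[{\bf Opposite and extreme elements}]
For nonzero $k,l\in G$ we write $k\perp l$, and call $k,l$ opposite, if $|k-l|=|k|+|l|$. A nonzero element which is not opposite to any element is called extreme. For $k,m\in G$ we write $k\preceq m$ if $k$ lies between $0$ and $m$, that is, if $|m|=|k|+|m-k|$.
\end{definition}

The relation $\perp$ is symmetric, no element is opposite to itself, and $k\perp l$ holds if and only if $-k\perp-l$. In particular, the negative of an extreme element is extreme. The relation $\preceq$ is transitive by the triangle inequality.

\begin{lemma}\label{opposite}
Let $G$ be an abelian group with a norm.
\begin{enumerate}[(1)]
\item If $k\perp l$, then $k\preceq k-l$ and $-l\preceq k-l$.
\item If $0\ne k\preceq m$ and $m\perp j$, then $k\perp j$.
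\item If $G$ is finite and $k\ne0$ is not extreme, then there is $l$ such that $k\perp l$ and $k-l$ is extreme.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is immediate from the definitions, since $(k-l)-k=-l$ and $(k-l)-(-l)=k$.

For (2), we have
\[
|k-j|\ge|m-j|-|m-k|=|m|+|j|-|m-k|=|k|+|j|.
\]

For (3), choose $l$ of largest norm among the elements opposite to $k$. Then $k-l\ne0$. Suppose that $(k-l)\perp m$ for some $m$. Then
\[
|k|+|l|+|m|=|k-l-m|\le|k|+|l+m|\le|k|+|l|+|m|.
\]
Hence $|l+m|=|l|+|m|>|l|$ and $k\perp(l+m)$, contrary to the choice of $l$.
\end{proof}

\subsection{Maximal independent sets}\hfill\\

\noindent Let $G$ be a finite abelian group with a norm. A subset of $G\setminus\{0\}$ is {\it independent} if no two of its elements are opposite. Every independent set is contained in a maximal one. For a maximal independent set $J$ we define $\chi_J\colon G\to\{0,1\}$ by
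\[
\chi_J(k)=\begin{cases}1&\text{if $k\in J$ and $-k\in J$,}\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{maximal}
Let $J$ be a maximal independent set.
\begin{enumerate}[(1)]
\item Every nonzero $k\notin J$ is opposite to an element of $J$.
\item If $k\in J$ and $k\preceq m$, then $m\in J$.
\item If $s$ is extreme, then $\chi_J(s)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is the maximality of $J$, and (3) follows by applying (1) to $s$ and $-s$. In (2) we have $m\ne0$, because $|m|\ge|k|>0$. If $m\notin J$, then $m\perp j$ for some $j\in J$. Lemma \ref{opposite}(2) gives $k\perp j$, which contradicts independence.
\end{proof}

\subsection{Antipodal spaces, discrepancy and extremal functions}\hfill\\

\noindent Let $(Z,d)$ be a finite metric space.

\begin{definition}[{\bf Discrepancy and extremal functions}]
The discrepancy of a function $u\colon Z\to\R$ is the function
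\[
D(u)(x)=\max_{y\in Z}\big(d(x,y)-u(x)-u(y)\big).
\]
We call $u$ extremal if $D(u)\equiv0$. The set of extremal functions, with the metric $\|u-v\|_\infty$, is denoted by $E(Z)$.
\end{definition}

Thus $u$ is extremal if and only if $u(x)+u(y)\ge d(x,y)$ for all $x,y$, and for each $x$ equality holds for some $y$. The space $E(Z)$ is the injective hull of $Z$ (see \cite{Isb}, \cite{Lan}), and it contains $Z$ as the set of distance functions $d(x,\cdot)$.

\begin{rmk}
Suppose that $Z$ has at least four points, diameter $\Delta$, and a transitive group of isometries. Put $\rho(x,y)=\exp\big((d(x,y)-\Delta)/2\big)$ for $x\ne y$, and $\rho(x,x)=0$. Then $\rho\le1$, and every point has an antipode, that is, a point at $\rho$-distance one. So $(Z,\rho)$ is an antipodal space in the sense of \cite{Bis}. For $\tau=\Delta/2-u$ and $x\ne y$ we have
\[
\tau(x)+\tau(y)+\log\rho(x,y)^2=d(x,y)-u(x)-u(y).
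\]
Therefore $D(u)$ is the discrepancy of $\tau$ as used in \cite{BP25}, with the diagonal term $y=x$ added, and $E(Z)$ is the part $\{\tau\le\Delta/2\}$ of the filling $\MM(Z,\rho)$. This dictionary explains our terminology, but the proofs do not depend on it.
\end{rmk}

The next Lemma is a standard consequence of the injectivity of $\R^n$ (cf.\ \cite{AP}, \cite{Lan}). It will allow us to return from the filling to $\R^n$.

\begin{lemma}\label{transplant}
If $Z$ embeds isometrically in $\R^n$, then so does $E(Z)$.
\end{lemma}

\begin{proof}
Let $f\colon Z\to\R^n$ be an isometric embedding. Define $\Phi\colon E(Z)\to\R^n$ by
\[
\Phi_i(u)=\min_{x\in Z}\big(f_i(x)+u(x)\big).
\]
Clearly $\Phi$ is $1$-Lipschitz. For $x,y\in Z$ we have $f_i(x)+u(x)\ge f_i(y)-d(x,y)+u(x)\ge f_i(y)-u(y)$. Together with $\Phi_i(u)\le f_i(y)+u(y)$, this gives
\begin{equation}\label{close}
\|\Phi(u)-f(y)\|_\infty\le u(y)\qquad\text{for all }y\in Z.
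\end{equation}
Now let $u,v\in E(Z)$. After interchanging them if necessary, there is $x$ with $v(x)-u(x)=\|u-v\|_\infty$. Choose $y$ with $v(x)+v(y)=d(x,y)$. By \eqref{close},
\[
\|\Phi(u)-\Phi(v)\|_\infty\ge d(x,y)-u(x)-v(y)=v(x)-u(x)=\|u-v\|_\infty. \qedhere
\]
\end{proof}

\section{Deformation of a norm inside its filling}\label{deformation}

Let $G\ne\{0\}$ be a finite abelian group with a norm $|\cdot|$, and let $J$ be a maximal independent set. Note that $J\ne\emptyset$. We move the point $0\in G\subset E(G)$ towards all the elements of $J$ at once. Define
\[
\gamma(y)=\begin{cases}-1&\text{if }y\in J,\\+1&\text{if }y\in G\setminus J,\end{cases}
\qquad\text{and}\qquad
u_t(y)=|y|+t\gamma(y)\quad\text{for }t>0.
\]
In particular $\gamma(0)=1$.

We shall use the following elementary fact twice. For finitely many pairs of real numbers $(\alpha_y,\beta_y)$ and all sufficiently small $t>0$,
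\begin{equation}\label{firstorder}
\max_y(\alpha_y+t\beta_y)=\alpha+t\max\{\beta_y:\alpha_y=\alpha\},\qquad\text{where }\alpha=\max_y\alpha_y.
\end{equation}

\begin{lemma}\label{extremal}
For all sufficiently small $t>0$, the function $u_t$ is extremal.
\end{lemma}

\begin{proof}
Fix $x\in G$. We have
\[
|x-y|-u_t(x)-u_t(y)=\big(|x-y|-|x|-|y|\big)-t\big(\gamma(x)+\gamma(y)\big).
\]
The first bracket is at most zero. It vanishes precisely when $x=0$, or $y=0$, or $x\perp y$. In each of these cases at most one of $x,y$ lies in $J$, so $\gamma(x)+\gamma(y)\ge0$.

By \eqref{firstorder}, it remains to find $y$ for which both brackets vanish. If $x\in J$, take $y=0$. If $x=0$, take any $y\in J$. Otherwise, take $y\in J$ opposite to $x$, which exists by Lemma \ref{maximal}(1). Thus $D(u_t)(x)=0$ for all small $t$.
\end{proof}

We next compute the distances between the translates of $u_t$. The commutativity of $G$ enters through Lemma \ref{opposite}(1).

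\begin{lemma}\label{translates}
For all sufficiently small $t>0$ and all $k\in G$,
\[
\|u_t(\,\cdot-k)-u_t\|_\infty=|k|-2t\chi_J(k).
\]
\end{lemma}

\begin{proof}
We may assume that $k\ne0$. Put $M(k)=\max_y\big(u_t(y-k)-u_t(y)\big)$. The left hand side equals $\max\{M(k),M(-k)\}$, and the right hand side is even in $k$. So it suffices to prove that $M(k)=|k|-2t\chi_J(k)$. We have
\[
u_t(y-k)-u_t(y)=\big(|y-k|-|y|\big)+t\big(\gamma(y-k)-\gamma(y)\big).
\]
The first bracket is at most $|k|$, with equality precisely on the set
\[
Y=\{0\}\cup\{y:y\perp k\}.
\]
By \eqref{firstorder}, for small $t$ we have $M(k)=|k|+t\max_{y\in Y}\beta(y)$, where $\beta(y)=\gamma(y-k)-\gamma(y)$.

For $y\in Y$ we have $y\preceq y-k$ and $-k\preceq y-k$. This is clear for $y=0$, and is Lemma \ref{opposite}(1) otherwise. By Lemma \ref{maximal}(2) it follows that
\begin{equation}\label{upward}
y-k\in J\quad\text{whenever $y\in Y$, and $y\in J$ or $-k\in J$.}
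\end{equation}
Hence $\beta(y)=0$ for $y\in Y\cap J$. For $y\in Y\setminus J$ we have $\gamma(y)=1$, so $\beta(y)\le0$. There are three cases.
\begin{enumerate}[(i)]
\item If $k\notin J$, then $Y\cap J\neq\emptyset$ by Lemma \ref{maximal}(1), so $\max_Y\beta=0$.
\item If $-k\notin J$, then $\beta(0)=0$, so $\max_Y\beta=0$.
\item If $k\in J$ and $-k\in J$, then $Y\cap J=\emptyset$ by independence, while $y-k\in J$ for all $y\in Y$ by \eqref{upward}. So $\beta\equiv-2$ on $Y$.
\end{enumerate}
In all cases $\max_Y\beta=-2\chi_J(k)$.
\end{proof}

\begin{prop}\label{deform}
Let $|\cdot|$ be an $n$-realizable norm on a finite abelian group $G\neq\{0\}$, and let $J$ be a maximal independent set. Then for all sufficiently small $t>0$,
\[
|k|_t=|k|-2t\chi_J(k)
\]
is an $n$-realizable norm on $G$.
\end{prop}

\begin{proof}
Translations are isometries of $G$, so by Lemma \ref{extremal} all the functions $u_t(\,\cdot-x)$, $x\in G$, belong to $E(G)$. By Lemma \ref{translates},
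\[
\|u_t(\,\cdot-x)-u_t(\,\cdot-z)\|_\infty=|x-z|_t\qquad\text{for all }x,z\in G.
\]
Hence $|\cdot|_t$ is even and subadditive. For small $t$ it is positive on $G\setminus\{0\}$, so it is a norm. If $\Phi\colon E(G)\to\R^n$ is the isometric embedding of Lemma \ref{transplant}, then $x\mapsto\Phi\big(u_t(\,\cdot-x)\big)$ is a realization of $|\cdot|_t$.
\end{proof}

\begin{example}
Let $G=\Z/6\Z$ with $(|1|,|2|,|3|)=(1,2,3)$. The choice $J=\{1,2,3\}$ gives the norm $(1,2,3-2t)$, whose only opposite pair is $\{1,-1\}$. A second deformation, with $J=\{1,2,-2,3\}$, gives the norm $(1,2-2t',3-2t-2t')$, which has no opposite pairs.

On the other hand, let $G=\{0,a,b,a+b\}$ be the Klein group with $|a|=|b|=1$ and $|a+b|=2$. The maximal independent sets are $\{a,a+b\}$ and $\{b,a+b\}$, and the relation $a\perp b$ survives both deformations.
\end{example}

\section{Proof of Theorem \ref{structure}}

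We may assume that $G\ne\{0\}$. Among all $n$-realizable norms on $G$, choose one for which the number of opposite pairs is as small as possible. We keep this norm fixed throughout the section.

\subsection{The functions $\chi_J$ are additive on opposite pairs}

\begin{lemma}\label{additive}
For every maximal independent set $J$ and all $k\perp l$,
\[
\chi_J(k-l)=\chi_J(k)+\chi_J(l).
\]
\end{lemma}

\begin{proof}
Consider the $n$-realizable norm $|\cdot|_t$ of Proposition \ref{deform}. For small $t$, each of the finitely many strict inequalities $|k-l|<|k|+|l|$ continues to hold for $|\cdot|_t$. So every opposite pair for $|\cdot|_t$ is an opposite pair for $|\cdot|$. By minimality, the two norms have the same opposite pairs. Thus for $k\perp l$ we have both $|k-l|=|k|+|l|$ and $|k-l|_t=|k|_t+|l|_t$. Subtracting gives the result.
\end{proof}

\subsection{Opposition is invariant under a change of sign}

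\begin{lemma}\label{symmetric}
If $k\perp m$, then $-k\perp m$. Consequently every maximal independent set $J$ satisfies $J=-J$, and $\chi_J$ is the indicator function of $J$.
\end{lemma}

\begin{proof}
Suppose that $k\perp m$, but that $-k$ and $m$ are not opposite. Then there is a maximal independent set $J$ containing $-k$ and $m$. By Lemma \ref{opposite}(3), there is $l$ such that $k\perp l$ and $k-l$ is extreme.

Since $k\perp m$ and $m\in J$, we have $k\notin J$. Since $-k\perp-l$ and $-k\in J$, we have $-l\notin J$. Therefore $\chi_J(k)=\chi_J(l)=0$. But $\chi_J(k-l)=1$ by Lemma \ref{maximal}(3), which contradicts Lemma \ref{additive}. This proves the first statement.

Now let $J$ be any maximal independent set and let $k\in J$. If $-k\notin J$, then $-k\perp j$ for some $j\in J$. The first statement gives $k\perp j$, which is impossible.
\end{proof}

\subsection{Differences of opposite elements are extreme}

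\begin{lemma}\label{short}
If $k\perp l$, then $k-l$ is extreme.
\end{lemma}

\begin{proof}
Suppose that $(k-l)\perp m$ for some $m$, and put $a=k$, $b=-l$, $c=-m$. These elements are nonzero, and
\begin{equation}\label{three}
|a+b+c|=|a|+|b|+|c|.
\end{equation}
By the triangle inequality, the norm of the sum of any two of them is the sum of their norms. So the elements $a+b$, $b+c$, $a+c$ are nonzero, and each of $a,b,c$ is $\preceq$ the two sums in which it occurs.

We claim that $\{a+b,\,b+c,\,a+c\}$ is independent. Any two of these sums have a common summand $e$. If they were opposite, then two applications of Lemma \ref{opposite}(2) would give $e\perp e$, which is impossible.

Let $J$ be a maximal independent set containing the three sums. By \eqref{three}, we have $a\perp-(b+c)$ and $b\perp-(a+c)$. Since $J=-J$ by Lemma \ref{symmetric}, it follows that $a,b\notin J$. Thus $\chi_J(k)=\chi_J(l)=0$, while $\chi_J(k-l)=\chi_J(a+b)=1$. This contradicts Lemma \ref{additive}.
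\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{structure}}]
Take the norm chosen above and any maximal independent set $J$. Lemma \ref{symmetric} gives $J=-J$ and property (1). If $k\perp l$, then by Lemmas \ref{additive}, \ref{short} and \ref{maximal}(3),
\[
\chi_J(k)+\chi_J(l)=\chi_J(k-l)=1.
\]
As $\chi_J$ is the indicator function of $J$, this is property (2).
\end{proof}

\section{Proof of Theorem \ref{abelian}}

The main step is the following statement.

\begin{prop}\label{count}
A finite abelian group $G$ which admits an $n$-realizable norm has at most $2^n$ elements.
\end{prop}

To prove it, take a norm and a set $J=-J$ as in Theorem \ref{structure}, and let $f\colon G\to\R^n$ be a realization of this norm. We construct an injective map $P\colon G\to\{-1,1\}^n$.

\subsection{Construction of the sign map $P$}\hfill\\

\noindent For distinct $x,y\in G$, consider the nonempty set
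\[
T(x,y)=\big\{\,i\in\{1,\dots,n\}\ :\ |f_i(x)-f_i(y)|=|x-y|\,\big\}
\]
of coordinates which attain their distance. We select one of these coordinates by the rule
\[
\sigma(x,y)=\begin{cases}\min T(x,y)&\text{if }y-x\in J,\\ \max T(x,y)&\text{if }y-x\notin J.\end{cases}
\]
Since $J=-J$, we have $\sigma(x,y)=\sigma(y,x)$. Define $P(x)=(P_1(x),\dots,P_n(x))$ by
\[
P_i(x)=\begin{cases}+1&\text{if there is $y\ne x$ with $\sigma(x,y)=i$ and $f_i(y)<f_i(x)$,}\\-1&\text{otherwise.}\end{cases}
\]

\subsection{The sign map is injective}

\begin{lemma}\label{noconflict}
There are no points $x,y,z\in G$ and index $i$ such that
\[
f_i(y)<f_i(x)<f_i(z)\qquad\text{and}\qquad\sigma(x,y)=\sigma(x,z)=i.
\]
\end{lemma}

\begin{proof}
Suppose that there are, and put $k=z-x$ and $l=y-x$. Then
\[
|k-l|\ge f_i(z)-f_i(y)=|k|+|l|,
\]
so $k\perp l$. By Theorem \ref{structure}(2), exactly one of $k,l$ belongs to $J$. Hence $i$ is the least element of one of the sets $T(x,y)$, $T(x,z)$, and the greatest element of the other. It follows that
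\begin{equation}\label{single}
T(x,y)\cap T(x,z)=\{i\}.
\end{equation}

By Theorem \ref{structure}(1), we also have $|k+l|=|k|+|l|$. So both $y$ and $z$ lie between $x$ and the point $w=x+k+l$, and $w\ne x$. Choose $j\in T(x,w)$ and a sign $\epsilon\in\{-1,1\}$ with $\epsilon\big(f_j(w)-f_j(x)\big)=|w-x|$. Applying \eqref{between} to $g=\epsilon f_j$, we get
\[
\epsilon\big(f_j(y)-f_j(x)\big)=|l|\qquad\text{and}\qquad\epsilon\big(f_j(z)-f_j(x)\big)=|k|.
\]
Thus $j\in T(x,y)\cap T(x,z)$, and $j=i$ by \eqref{single}. But these equations say that $f_j(y)$ and $f_j(z)$ lie on the same side of $f_j(x)$, whereas $f_i(y)$ and $f_i(z)$ lie on different sides of $f_i(x)$. This is a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{count}}]
Let $x\ne z$ and put $i=\sigma(x,z)$. Then $f_i(x)\ne f_i(z)$, say $f_i(x)<f_i(z)$. We have $P_i(z)=+1$ by definition, and $P_i(x)=-1$ by Lemma \ref{noconflict}. So $P$ is injective, and $G$ has at most $2^n$ elements.
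\end{proof}

\subsection{From commuting maps to abelian groups}

\begin{proof}[{\bf Proof of Theorem \ref{abelian}}]
We may assume that $S\neq\emptyset$. Fix $x_0\in S$. Let $\FF$ be the given family, and let $G$ be the commutative semigroup generated by $\FF$ and the identity, written under composition in this proof. Its elements are nonexpansive.

If $A,B\in G$ agree at $x_0$, then $A(Fx_0)=F(Ax_0)=F(Bx_0)=B(Fx_0)$ for all $F\in\FF$, so $A=B$ by transitivity. Given $A\in G$, choose $F\in\FF$ with $F(Ax_0)=x_0$. Then $FA=AF$ is the identity. So $G$ is an abelian group, and $A\mapsto Ax_0$ is a bijection from $G$ onto $S$.

Every element of $G$ is nonexpansive and has a nonexpansive inverse, so it is an isometry of $S$. Therefore $|A|=\|Ax_0-x_0\|_\infty$ is a bounded norm on $G$, and $A\mapsto Ax_0$ is a realization of it in $\R^n$. The group $G$ is finite by Lemma \ref{finite} in the Appendix. By Proposition \ref{count}, $\#S=\#G\le2^n$.
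\end{proof}

\section{Some Applications}

\subsection{Periods of sup-norm nonexpansive maps}

\begin{proof}[{\bf Proof of Theorem \ref{periods}}]
Let $S$ be the orbit of a periodic point of minimal period $p$. The restrictions to $S$ of the iterates of $F$ form a transitive commuting family of nonexpansive self-maps. By Theorem \ref{abelian}, $p=\#S\le2^n$.

The converse is well known. Choose a set $S\subset\{0,1\}^n$ with $p$ elements, and a cyclic permutation $\pi$ of $S$. All nonzero distances in $S$ equal one, so $\pi$ is an isometry. The formula
\[
F_i(x)=\min_{s\in S}\big(\pi(s)_i+\|x-s\|_\infty\big),\qquad i=1,\dots,n,
\]
defines a sup-norm nonexpansive map $F\colon\R^n\to\R^n$ which extends $\pi$.
\end{proof}

\subsection{Convergence of bounded orbits}\hfill\\

\noindent The passage from periodic orbits to limit sets is classical (cf.\ \cite{DS}, \cite[Chapter 4]{LN}). We include the short argument.

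\begin{proof}[{\bf Proof of Corollary \ref{convergence}}]
Let $S\subset\Omega$ be the set of limits of subsequences of $(F^k(x))_{k\ge1}$. It is nonempty and compact, and $F(S)\subset S$. Let $\FF$ be the closure of $\{F^k|_S:k\ge1\}$ under uniform convergence. By the Arzel\`a--Ascoli theorem $\FF$ is compact. Its elements are nonexpansive self-maps of $S$, and they commute with each other.

Given $y,z\in S$, choose integers $a_j<b_j$ with $F^{a_j}(x)\to y$ and $F^{b_j}(x)\to z$. Then
\[
\|F^{b_j-a_j}(y)-z\|_\infty\le\|y-F^{a_j}(x)\|_\infty+\|F^{b_j}(x)-z\|_\infty\longrightarrow0.
\]
So $\FF$ is transitive, and $p=\#S\le2^n$ by Theorem \ref{abelian}. As $S$ is finite, $\FF$ consists of the maps $F^k|_S$ themselves. Hence $S$ is a single periodic orbit, of period $p$.

Fix $y\in S$, and choose integers $a_j$, all congruent modulo $p$, with $F^{a_j}(x)\to y$. For $kp\ge a_j$, the point $y'=F^{kp-a_j}(y)$ does not depend on $k$ or $j$, and
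\[
\|F^{kp}(x)-y'\|_\infty\le\|F^{a_j}(x)-y\|_\infty.
\]
Therefore $F^{kp}(x)\to y'$.
\end{proof}

\subsection{Polyhedral norms and Thompson's metric}\hfill\\

\noindent Let $C\subset\R^n$ be a closed polyhedral cone with nonempty interior which contains no line. Write $C=\{x:\psi_1(x)\ge0,\dots,\psi_m(x)\ge0\}$, where the linear functionals $\psi_i$ correspond to the $m$ facets of $C$. {\it Thompson's metric} on the interior of $C$ is given by
\[
d_T(x,y)=\max_{1\le i\le m}\big|\log\psi_i(x)-\log\psi_i(y)\big|.
\]

\begin{coro}
Let $X$ be either a finite dimensional normed space whose unit ball is a polytope with $2m$ facets, or the interior of a cone as above with $m$ facets, equipped with Thompson's metric. Then every periodic point of a nonexpansive self-map of a subset of $X$ has minimal period at most $2^m$. The bound is attained for Thompson's metric on the positive orthant of $\R^m$.
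\end{coro}

\begin{proof}
In the first case the norm has the form $\max_{i\le m}|\varphi_i(x)|$ for linear functionals $\varphi_i$, so $x\mapsto(\varphi_i(x))_i$ embeds $X$ isometrically in $(\R^m,\|\cdot\|_\infty)$. In the second case the map $x\mapsto(\log\psi_i(x))_i$ does so, and for the positive orthant it is surjective. Now apply Theorem \ref{periods}.
\end{proof}

\appendix

\section{Finiteness}

The following fact is known (see \cite{Nus}, \cite{LyN} and \cite[Chapter 4]{LN}). We give a proof in our notation. It is not needed for Theorem \ref{periods}, where the set is finite from the start.

\begin{lemma}\label{finite}
An abelian group $G$ with a bounded $n$-realizable norm is finite.
\end{lemma}

\begin{proof}
Let $f$ be a realization, and call the $2n$ functions $\pm f_i$ the signed coordinates. Suppose that $G$ contains an infinite sequence of distinct points $x_0,x_1,\dots$. Colour each pair $a<b$ by a signed coordinate $g$ with $g(x_b)-g(x_a)=|x_b-x_a|$. By Ramsey's theorem, after passing to a subsequence we may assume that all pairs have the same colour. Put $k_a=x_a-x_0$ for $0\le a\le2n$. Then
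\[
|k_b|-|k_a|=|k_b-k_a|>0\qquad\text{for }a<b.
\]
Let $\eta>0$ be the least of these numbers. Put $L=\sup\{|s|:k_{2n}\preceq s\}$, which is finite, and choose $s$ with $k_{2n}\preceq s$ and $|s|>L-\eta$.

For each $a$ we have $k_a\preceq k_{2n}\preceq s$, so $0$ lies between $-k_a$ and $s-k_a$. Choose a signed coordinate $g_a$ with $g_a(s-k_a)-g_a(-k_a)=|s|$. By \eqref{between},
\[
g_a(0)-g_a(-k_a)=|k_a|\qquad\text{and}\qquad g_a(s-k_a)-g_a(0)=|s|-|k_a|.
\]
There are $2n+1$ indices, so $g_a=g_b$ for some $a<b$. Then the element $s'=s+k_b-k_a$ satisfies
\[
|s'|\ge g_a(s-k_a)-g_a(-k_b)=|s|-|k_a|+|k_b|=|s|+|s'-s|.
\]
Hence $k_{2n}\preceq s\preceq s'$ and $|s'|\ge|s|+\eta>L$, contrary to the definition of $L$.
\end{proof}

\end{document}
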